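# Connectivity-$c$ mimicking networks with $O(kc^2)$ edges, via a quadratic cut-covering lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connectivity-$c$ mimicking network preserves, up to the value $c$, all minimum cuts between subsets of $k$ terminals. We show that one with at most $16kc^2$ edges can always be obtained by contracting edges. The best previous bound was $O(kc^3)$. The new bound is optimal up to a constant factor for contraction-based networks, and up to a factor $O(\log^4 c)$ for arbitrary networks. In particular, the conjectured bound $O(kc)$ is false. We also construct a network with $O(kc^2\log 2c)$ edges in randomized polynomial time. The main tool is an improvement of the Kratsch–Wahlström cut-covering lemma from cubic to quadratic size for all digraphs. This was previously known only for acyclic digraphs.

## 1. Introduction

Let $G=(V,E)$ be an undirected multigraph with $n$ vertices, $m$ edges and a set $\mathcal T$ of $k$ terminals. Let $c\ge1$ be an integer. An edge of integer capacity $w$ is treated as $\min(w,c)$ parallel edges. Write $\delta(X)$ for the set of edges with exactly one end in $X$. For disjoint $A,B\subseteq\mathcal T$, let
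$$\lambda_G(A,B)=\min\{|\delta(X)|: A\subseteq X\subseteq V\setminus B\}.$$
A graph $H$ containing the terminals is a *connectivity-$c$ mimicking network* for $G$ if
$$\min(c,\lambda_H(A,B))=\min(c,\lambda_G(A,B))\qquad\text{for all disjoint }A,B\subseteq\mathcal T.$$

The network is *contraction-based* if it arises from $G$ by identifying vertices, deleting loops and keeping parallel edges. As in [3], terminals may be identified with each other, and $\lambda_H(A,B)=\infty$ if the images of $A$ and $B$ meet. To keep the terminals distinct, attach each one to its image by $c$ parallel edges. This costs $kc$ more edges.

### Previous results

The notion was introduced by Chalermsook, Das, Laekhanukit and Vaz [1] and by Liu, Peng and Sellke [2].

| Source | Size | Construction time |
|---|---|---|
| Chalermsook, Das, Laekhanukit, Vaz [1] | $3^c\,ck$ | $2^{O(c^2)}k^2m^2$ |
| Chalermsook et al. [3] | $O(kc^4)$ | $m(c\log n)^{O(c)}$ |
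| Liu [4] | $O(kc^3)$ | $m(c\log n)^{O(c)}$, using [3] |
| Liu [4] | $O(kc^3\log^{3/2}n\log\log n)$ | polynomial |
| Jiang, Huang, Saranurak, Zhang [5] | $O(kc^3\log^{3/2}(kc))$ | polynomial |
| **This paper** | $O(kc^2)$ | $m(c\log n)^{O(c)}$, using [3] |
| **This paper** | $O(kc^2\log 2c)$ | polynomial |

The bounds of [4, 5] are still the best ones reported by Eiben, Sharma and Wahlström [9] in November 2026. The known lower bound is $2kc$ edges [3]. The authors of [3] suggested that $O(kc)$ is the truth. Liu [4] asked for the optimal dependence on $c$, suggesting $O(kc^2)$ or even $O(kc)$.

The earlier polynomial upper bounds rest on the cut-covering method of Kratsch and Wahlström [6]. In a digraph with $k$ terminals, it gives $O(k^3)$ vertices that contain a minimum vertex cut between every two sets of terminals. Koana and Kumabe [8] derandomized it with the same size. He, Li and Wahlström [7] obtained $O(k^2)$ for acyclic digraphs, and $\Omega(k^2)$ is necessary [6, 7]. For general digraphs, and even for undirected edge cuts, the bound has remained cubic (see [9, Table 1]).

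### New results

Put $K=\sum_{\tau\in\mathcal T}\min(c,\,1+\deg\tau)$, so that $K\le kc$.

**Theorem 1 (upper bound).**

(a) Every $(G,\mathcal T)$ has a connectivity-$c$ mimicking network, obtained by contracting edges, with at most $16cK\le16kc^2$ edges.

(b) One with $O(cK\log 2c)$ edges can be computed, with error probability at most $\varepsilon$, in time polynomial in $n$, $m$, $c$ and $\log(1/\varepsilon)$.

Chalermsook et al. [3, Theorem 1.1(1) and the footnote following it] show the following. If networks with $kf(c)$ edges can always be obtained by contracting edges, then their algorithm finds a network with $O(kf(c))$ edges in time $m(c\log n)^{O(c)}$. Together with part (a), this gives the first new row of the table.

**Theorem 2 (lower bounds).** Let $c$ be sufficiently large and let $k\ge8\log_2c+40$.

(a) For some graph with $k$ terminals, every contraction-based connectivity-$c$ mimicking network has $\Omega(kc^2)$ vertices and $\Omega(kc^2)$ edges, even if parallel edges are counted once.

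(b) For some graph with $k$ terminals, every connectivity-$c$ mimicking network has $\Omega(kc^2/\log^4c)$ edges, even if arbitrary nonnegative real capacities are allowed.

To state the main tool, let $D$ be a digraph. An *$(A,B)$-separator* is a vertex set that meets every directed path from $A$ to $B$, including paths of length zero. It may intersect $A\cup B$. A minimum $(A,B)$-separator $C$ is *closest to $B$* if $C$ is the only $(C,B)$-separator of size at most $|C|$. Such a separator always exists (Lemma 4).

**Theorem 3 (quadratic cut covering).** Let $D$ be any digraph and let $S,T\subseteq V(D)$.

(a) There is a set $J\subseteq V(D)$ with $|J|\le|S||T|$ such that $C\setminus B\subseteq J$ whenever $A\subseteq S$, $B\subseteq T$, and $C$ is a minimum $(A,B)$-separator closest to $B$.

(b) For each integer $r\ge1$ there is a set $J$ with $|J|\le r|S|$ that has this property for all such triples $(A,B,C)$ with $|T\setminus B|+|C|<r$.

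These sets can be computed, with error probability at most $\varepsilon$, in time polynomial in $|V(D)|$ and $\log(1/\varepsilon)$.

Theorem 3 also determines the optimal size of exact vertex cut sparsifiers. Keep only the vertices of $J\cup S\cup T$. Put an arc $uv$ whenever $D$ has a path from $u$ to $v$ with no kept internal vertex. A set of kept vertices separates $A$ from $B$ in the new digraph exactly when it does so in $D$. Hence all terminal minimum cut values are preserved on $O(k^2)$ vertices, where $k=|S\cup T|$. This matches the lower bound in [7].

### The main idea

Kratsch and Wahlström bound the number of essential vertices by the dimension of a tensor product of three spaces. He, Li and Wahlström use only two factors. With two factors, the linear functional that should single out a cut vertex $v$ can also be nonzero on vertices downstream of $v$. In an acyclic digraph this gives a triangular system, which is enough.

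We use their two factors, but multiply every arc weight in one factor by a formal variable $t$. All the unwanted terms then become divisible by $t$, whether or not there are cycles. Modulo $t$, the system is diagonal.

The passage from Theorem 3 to Theorem 1(a) follows Liu's decomposition and rank-truncation scheme [4]. The proofs below use only Menger's theorem, the Schwartz–Zippel lemma, linear algebra and linear programming.

## 2. Proof of Theorem 3

In this section $V=V(D)$ and $n=|V|$. We may assume that $D$ has no loops or parallel arcs. Form $\widehat D$ from $D$ by adding, for each $v\in V$, a copy $\hat v$ with arcs to all out-neighbours of $v$ and no incoming arcs. For an $(A,B)$-separator $C$, let $R(C)$ be the set of vertices of $D-C$ that can reach $B$ in $D-C$.

The next lemma is known [6, 7]. We include its proof.

**Lemma 4.** Some minimum $(A,B)$-separator is closest to $B$. If $C$ is such a separator and $v\in C\setminus B$, then $\widehat D$ contains $|C|+1$ vertex-disjoint paths from $C\cup\{\hat v\}$ to $B$.

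*Proof.* A minimum separator $C$ is determined by $R=R(C)$. Indeed, the vertices outside $R$ that lie in $B$ or have an arc into $R$ form a separator contained in $C$, so they form $C$.

Choose a minimum separator $C$ with $R(C)$ minimal. Let $C'$ be a $(C,B)$-separator with $|C'|\le|C|$. Then $C'$ is also a minimum $(A,B)$-separator. A path to $B$ that avoids $C'$ also avoids $C$, so $R(C')\subseteq R(C)$. By minimality the two sets are equal, and so $C'=C$.

Now let $C$ be closest to $B$, and suppose the paths do not exist. By Menger's theorem, $\widehat D$ has a $(C\cup\{\hat v\},B)$-separator $C'$ with $|C'|\le|C|$. Then $C'\cap V$ is a $(C,B)$-separator in $D$, so $C'=C$. Since $C\setminus\{v\}$ is not a $(C,B)$-separator, some path from $v$ to $B$ avoids $C\setminus\{v\}$. This path has an arc, because $v\notin B$. Replacing its first vertex by $\hat v$ gives a path that avoids $C'$, a contradiction. ∎

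If $C\setminus B\ne\emptyset$, Lemma 4 gives $|C|<|B|$, and hence $|T\setminus B|+|C|<|T|$. So part (a) follows from part (b) with $r=|T|$ (it is trivial if $T=\emptyset$). It therefore suffices to prove (b) for $r\le|T|$.

Call $(A,B,C,v)$ *admissible* if $(A,B,C)$ is as in (b) and $v\in C\setminus B$.

### Step 1: generic coefficients

We choose three integer matrices:

- $\mathbf X$, indexed by $V\times V$ and zero outside the arcs of $D$;
- $\mathbf Y$, indexed by $V(\widehat D)\times V(\widehat D)$ and zero outside the arcs of $\widehat D$;
- $\Gamma$, indexed by $V(\widehat D)\times\{1,\dots,r\}$ and zero outside the rows in $T$.

Write $\operatorname{adj}$ for the adjugate. We require (G0) below, and (G1) and (G2) for every admissible tuple.

**(G0)** Every principal submatrix of $I-\mathbf Y$ is nonsingular.

**(G1)** The submatrix $\operatorname{adj}(I-\mathbf X)[A,C]$ has rank $|C|$.

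**(G2)** The rows of $\Gamma$ indexed by $T\setminus B$, together with the rows of $\operatorname{adj}(I-\mathbf Y)\,\Gamma$ indexed by $C\cup\{\hat v\}$, are linearly independent.

We check that each single requirement holds for some choice of the entries. For (G0), take $\mathbf Y=0$.

For the others we use the following observation, which underlies Mason's representation of gammoids [10]. Let $\mathbf Z$ be the 0/1 matrix of the arcs of a family of vertex-disjoint paths. Then $\mathbf Z$ is nilpotent, and
$$\operatorname{adj}(I-\mathbf Z)=(I-\mathbf Z)^{-1}=\sum_{i\ge0}\mathbf Z^i.$$
Restricting the rows to the first vertices of the paths and the columns to the last vertices gives a permutation matrix.

For (G1), apply this to $|C|$ disjoint paths from $A$ to $C$, which exist by Menger's theorem.

For (G2), apply it to the paths of Lemma 4, and let $B'\subseteq B$ be their last vertices. Let the first $|T\setminus B|+|C|+1\le r$ columns of $\Gamma$ be the unit vectors of the vertices in $(T\setminus B)\cup B'$. On these columns, the rows in (G2) form a block triangular matrix. Its diagonal blocks are an identity matrix and a permutation matrix.

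Thus each requirement follows from the nonvanishing of a minor that is a nonzero polynomial in the entries. There are $2^{O(n)}$ such minors, each of degree at most $2n^2$. By the Schwartz–Zippel lemma, independent random entries with $O(n+\log(1/\varepsilon))$ bits satisfy all requirements with probability at least $1-\varepsilon$. Fix such a choice.

### Step 2: a small space containing approximate unit vectors

Let $t$ be an indeterminate. Let $\mathcal O\subseteq\mathbb Q(t)$ be the ring of rational functions with no pole at $0$. Put
$$P=(I-t\mathbf X)^{-1},\qquad P'=(I-\mathbf Y)^{-1}\Gamma .$$
Note that $P'$ does not depend on $t$. Define a matrix $N$, with rows indexed by $S\times\{1,\dots,r\}$ and columns by $V$, by
$$N_{(s,j),u}=P_{s,u}\,P'_{\hat u,j}.$$
Let $\mathcal W$ be its row space over $\mathbb Q(t)$. Then $\dim\mathcal W\le r|S|$.

**Lemma 5.** For every admissible $(A,B,C,v)$ there is $w\in\mathcal W$ with $w_v=1$ and $w_u\in t\mathcal O$ for all $u\ne v$.

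*Proof.* Let $R=R(C)$ and $Q=V\setminus(C\cup R)$. There is no arc from $Q$ to $R$. Also $A\cap R=\emptyset$ and $B\cap Q=\emptyset$.

*The backward vector.* By (G0) and (G2), there is $z\in\mathbb Q^r$ such that $\Gamma z$ vanishes on $T\setminus B$ and the column vector $\beta=P'z$ satisfies
$$\beta|_C=0,\qquad \beta_{\hat v}=1.$$
We have $\beta=\Gamma z+\mathbf Y\beta$, and $\Gamma z$ is supported on $B$. All out-neighbours of vertices of $Q$ lie in $Q\cup C$. Therefore
$$(I-\mathbf Y[Q,Q])\,\beta|_Q=0,$$
and (G0) gives $\beta|_Q=0$. For $u\in Q$, the out-neighbours of $\hat u$ also lie in $Q\cup C$. Hence
$$\beta_{\hat u}=0\qquad(u\in Q).\tag{1}$$

*The forward vector.* By (G1), some $|C|\times|C|$ minor of $\operatorname{adj}(I-t\mathbf X)[A,C]$ is nonzero at $t=1$. So $P[A,C]$ has rank $|C|$ over $\mathbb Q(t)$. Choose a row vector $a\in\mathbb Q(t)^V$, supported on $A$, such that $\alpha=aP$ satisfies
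$$\alpha_v=1,\qquad \alpha_u=0\quad(u\in C\setminus\{v\}).\tag{2}$$
We have $\alpha=a+t\alpha\mathbf X$. The vector $a$ vanishes on $R$, and all in-neighbours of vertices of $R$ lie in $R\cup C$. Therefore
$$\alpha|_R\,(I-t\mathbf X[R,R])=t\,\mathbf X[\{v\},R].$$
The determinant of $I-t\mathbf X[R,R]$ has constant term $1$, so the inverse matrix has entries in $\mathcal O$. Hence
$$\alpha_u\in t\mathcal O\qquad(u\in R).\tag{3}$$

*The product.* Put
$$w_u=\alpha_u\beta_{\hat u}=\sum_{s\in S}\sum_{j=1}^r a_sz_jN_{(s,j),u}.$$
Then $w\in\mathcal W$ and $w_v=1$. By (1), $w$ vanishes on $Q$, so any poles of $\alpha$ on $Q$ are harmless. By (2), $w$ vanishes on $C\setminus\{v\}$. By (3), and because the entries of $\beta$ are rational numbers, $w_u\in t\mathcal O$ for $u\in R$. ∎

### Step 3: choosing the pivots

Run Gauss–Jordan elimination on $N$, one row at a time. If the current row is zero, discard it. Otherwise choose as pivot a nonzero entry of least order at $t=0$, where poles have negative order. Divide the row by the pivot, so that all its entries lie in $\mathcal O$. Then clear the pivot column in all other rows. The rows processed earlier stay in $\mathcal O^V$, because the multiplier used for such a row is one of its own entries.

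Let $J$ be the set of pivot columns, so $|J|=\dim\mathcal W\le r|S|$. The final rows form a basis $(w^{(j)})_{j\in J}$ of $\mathcal W$. They have entries in $\mathcal O$ and restrict to the identity matrix on the columns $J$. Thus every $w\in\mathcal W$ satisfies
$$w=\sum_{j\in J}w_j\,w^{(j)}.$$

Take an admissible tuple and the vector $w$ of Lemma 5. If $v\notin J$, all the coefficients $w_j$ lie in $t\mathcal O$. Then $1=w_v\in t\mathcal O$, which is false. Hence $v\in J$, as required.

Every nonzero entry that appears during the elimination is, up to sign, a ratio of minors of $N$. Its degree and the bit length of its coefficients are therefore polynomially bounded. So $J$ is computed in polynomial time. This proves Theorem 3. ∎

## 3. Proof of Theorem 1(a)

Form $G^+$ by attaching $\min(c,1+\deg\tau)$ new leaves to each terminal $\tau$. There are $K$ leaves in total. In Sections 3 and 4, $\delta$ refers to $G^+$.

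A *region* is a set $Z\subseteq V$, so it contains no new leaf. Its *ports* are the edges of $\delta(Z)$, and a port is *located* at its end in $Z$. Write $E(Z)$ for the set of edges with both ends in $Z$. For $Y\subseteq Z$, let

- $\mu_Z(Y)$ be the number of ports of $Z$ located in $Y$;
- $e_Z(Y)$ be the number of edges between $Y$ and $Z\setminus Y$.

Thus $|\delta(Y)|=\mu_Z(Y)+e_Z(Y)$. Call $Z$ *$d$-unbreakable* if every $Y\subseteq Z$ with $e_Z(Y)\le c$ satisfies $\min(\mu_Z(Y),\mu_Z(Z\setminus Y))<d$.

**Lemma 6.** Let $Z$ be $d$-unbreakable. There is a set $F_Z\subseteq E(Z)$ with $|F_Z|\le(d+2c)|\delta(Z)|$ and the following property. For every $X\subseteq V(G^+)$ with $|\delta(X)|\le c$, there is a set $X'$ with
$$X'\setminus Z=X\setminus Z,\qquad|\delta(X')|\le|\delta(X)|,\qquad\delta(X')\cap E(Z)\subseteq F_Z.$$

*Proof.* Let $D$ be the digraph with vertex set $E_Z=E(Z)\cup\delta(Z)$, in which two edges are joined in both directions if they share an end in $Z$. Apply Theorem 3(b) with $S=T=\delta(Z)$ and $r=d+2c$. Put $F_Z=J\cap E(Z)$.

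Let $X$ be given. Then $e_Z(X\cap Z)\le c$. The conclusion is invariant under complementing both $X$ and $X'$, so we may assume $\mu_Z(X\cap Z)<d$.

Let $A$ be the set of ports whose end outside $Z$ lies in $X$, and let $B$ be the remaining ports. Each port in $A$ is located in $X$ or belongs to $\delta(X)$. Hence $|A|<d+c$.

The set $\delta(X)\cap E_Z$ is an $(A,B)$-separator in $D$, because uncut edges that share an end lie on the same side of the cut. Let $C$ be a minimum $(A,B)$-separator closest to $B$. Then
$$|C|\le|\delta(X)\cap E_Z|\le c.$$
So $|T\setminus B|+|C|=|A|+|C|<r$, and therefore $C\cap E(Z)\subseteq F_Z$.

Let $Y$ be the set of vertices of $Z$ incident with an edge of $R(C)$. Put $X'=(X\setminus Z)\cup(Z\setminus Y)$. Consider an edge $f\in E_Z\setminus C$.

- Suppose $f\in R(C)$. Its ends in $Z$ lie in $Y$, and $f\notin A$. So both ends of $f$ are outside $X'$.
- Suppose $f\notin R(C)$. It has no end in $Y$, since otherwise it could reach $B$ in $D-C$. Also $f\notin B$. So both ends of $f$ are in $X'$.

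Hence $\delta(X')\cap E_Z\subseteq C$. Edges outside $E_Z$ are unaffected by the change from $X$ to $X'$. All three conclusions follow. ∎

**Lemma 7.** Suppose $V$ is partitioned into $d$-unbreakable regions, with at most $K$ edges between different regions. Then contracting edges of $G$ gives a connectivity-$c$ mimicking network with at most $3K(d+2c)+K$ edges. Given the partition, it can be computed in randomized polynomial time.

*Proof.* Let $F$ consist of all the sets $F_Z$ and all edges between different regions. Since $\sum_Z|\delta(Z)|\le3K$, we have $|F|\le3K(d+2c)+K$. Obtain $H$ by contracting every edge of $G$ outside $F$.

Contraction does not decrease minimum cuts. So it suffices to show $\lambda_H(A,B)\le\lambda$ whenever $\lambda=\lambda_G(A,B)<c$.

Take a minimum $(A,B)$-cut in $G$, and put each leaf on the side of its terminal. Apply Lemma 6 to the regions one after another. A change inside one region does not affect the edges inside another. We obtain a set $X^*$ with $|\delta(X^*)|\le\lambda$ and $\delta(X^*)\cap E\subseteq F$, and no leaf has changed sides.

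Suppose some $\tau\in A\cup B$ is now separated from its leaves. Since $\lambda<c$, it has fewer than $c$ leaves, and hence exactly $1+\deg\tau$ leaves. Moving $\tau$ back to the side of its leaves strictly decreases the cut. Doing this for all such terminals gives an $(A,B)$-cut with fewer than $\lambda$ edges, which is impossible.

So $X^*\cap V$ is an $(A,B)$-cut of $G$ with at most $\lambda$ edges, all in $F$. It survives the contraction. ∎

**Proof of Theorem 1(a).** We use the decomposition of [4]. Start with the single region $V$. While some region $Z$ is not $3c$-unbreakable, split it into $Y$ and $Z\setminus Y$, where $e_Z(Y)\le c$ and each part contains at least $3c$ ports of $Z$.

The potential $\sum_Z(|\delta(Z)|-3c)$ starts at $K-3c$. Each split lowers it by $3c-2e_Z(Y)\ge c$. After any split every region has at least $3c$ ports, so the potential is nonnegative. Hence there are at most $K/c$ splits, and at most $K$ edges between regions.

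Lemma 7 with $d=3c$ gives at most $15cK+K\le16cK$ edges. ∎

## 4. Proof of Theorem 1(b)

It remains to find, in polynomial time, a partition as in Lemma 7 with $d=O(c\log 2c)$. We use flow duality and region growing in the style of Leighton and Rao [11]. Sparse-cut approximations whose loss is logarithmic in the cut size also appear in [12]. Set
$$g=20c,\qquad q=\lceil\log_2g\rceil,\qquad\rho=8q+4,\qquad d=10\rho c.$$

**Lemma 8.** Given a region $Z$, a deterministic polynomial-time algorithm does one of the following.

1. It correctly reports that $Z$ is $d$-unbreakable.
2. It finds $Y\subseteq Z$ with $0<\mu_Z(Y)<g$ and $e_Z(Y)\le\mu_Z(Y)/2$.
3. It finds $Y\subseteq Z$ with $e_Z(Y)\le5c$ and $\mu_Z(Y),\mu_Z(Z\setminus Y)\ge15c$.

*Proof.* We drop the subscript $Z$. If a component $Y$ of $G[Z]$ has $0<\mu(Y)<g$, it gives outcome 2. Assume there is no such component.

Solve the following linear program. For each port $x$, choose a probability distribution $\pi_x$ on the ports with all probabilities at most $1/g$. Simultaneously for all ports $x$ and $y$, route $\pi_x(y)$ units of flow in $G[Z]$ from the location of $x$ to the location of $y$. Minimize the maximum total flow on an edge. Let $\rho^*$ be the optimum. For $Y\subseteq Z$, write $\pi_x(Y)$ for the probability of the ports located in $Y$.

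**Case $\rho^*\le\rho$.** For each pair of ports $x,x'$, minimize
$$h(Y)=e(Y)+g\,\pi_x(Z\setminus Y)+g\,\pi_{x'}(Y)$$
over $Y\subseteq Z$. This is a minimum cut computation. If $h(Y)\le5c$, then $e(Y)\le5c$ and
$$\mu(Y)\ge g\,\pi_x(Y)\ge g-5c=15c.$$
Likewise $\mu(Z\setminus Y)\ge15c$. This is outcome 3.

If no pair gives such a set, we report outcome 1. To see that this is correct, suppose $e(Y)\le c$ and $\mu(Y),\mu(Z\setminus Y)\ge d$. At most $\rho c=d/10$ units of flow cross this cut. By averaging, some port $x$ located in $Y$ has $\pi_x(Z\setminus Y)\le1/10$. Similarly some port $x'$ has $\pi_{x'}(Y)\le1/10$. For this pair $h(Y)\le c+2c+2c$, a contradiction.

**Case $\rho^*>\rho$.** Linear programming duality gives edge lengths $\ell\ge0$ on $G[Z]$, of total length $1$, such that
$$\rho^*=\sum_x\bigl(\text{average $\ell$-distance from $x$ to its $g$ nearest ports}\bigr).$$
Here $x$ counts as one of its own nearest ports. Let $r_x$ be the distance from $x$ to its $g$-th nearest port. Then $\sum_xr_x>\rho$, and fewer than $g$ ports are at distance less than $r_x$ from $x$.

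Let $U$ be the set of ports with $r_x>0$. While $U\ne\emptyset$, perform the following round.

- Choose $x\in U$ with $r_x$ maximum, and put $\Delta=r_x/(2q+1)$.
- For $0\le j\le q$ let $U_j=\{y\in U:\operatorname{dist}(x,y)\le2j\Delta\}$. Since $|U_0|\ge1$ and $|U_q|<g\le2^q$, some $j<q$ has $|U_{j+1}|\le2|U_j|$. Call this $U_j$ the *core*.
- For $0\le\theta<\Delta$ let $Y_\theta$ be the set of vertices within distance $\theta$ of the core. There are at most $|Z|$ distinct such sets, and $|U_j|\le\mu(Y_\theta)<g$. If one of them has $e(Y_\theta)\le\mu(Y_\theta)/2$, return it as outcome 2.
- Otherwise delete $U_{j+1}$ from $U$.

Suppose no round returns a set. Then every round satisfies
$$\int_0^\Delta e(Y_\theta)\,d\theta\ \ge\ \frac{\Delta|U_j|}{2}\ \ge\ \frac{r_x|U_{j+1}|}{\rho}\ \ge\ \frac1\rho\sum_{y\in U_{j+1}}r_y .$$
View each edge $f$ as a segment of length $\ell_f$. The integral is at most the total length of the part of the graph at distance less than $\Delta$ from the core.

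These parts are disjoint for different rounds. Indeed, every later core is at distance more than $2\Delta$ from the present one, and its value of $\Delta$ is no larger. Summing over the rounds gives $1\ge\rho^{-1}\sum_yr_y>1$, a contradiction. ∎

**Proof of Theorem 1(b).** If $K<2d$, the single region $V$ is $d$-unbreakable. Otherwise start with $V$ as the only *active* region. Repeatedly take an active region $Z$. If $|\delta(Z)|<2d$, it is $d$-unbreakable, and we declare it finished. Otherwise apply Lemma 8.

- In outcome 1, declare $Z$ finished.
- In outcome 2, declare $Y$ finished and keep $Z\setminus Y$ active. The region $Y$ is $d$-unbreakable because $|\delta(Y)|<3g/2<d$.
- In outcome 3, replace $Z$ by the active regions $Y$ and $Z\setminus Y$.

Every active region has at least $15c$ ports; in outcome 2 this holds because $2d-g\ge15c$. So
$$\Phi=\sum_{Z\text{ active}}\bigl(|\delta(Z)|-15c\bigr)$$
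is always nonnegative. Initially it is less than $K$.

Declaring $Z$ finished does not increase $\Phi$. Outcome 2 lowers $\Phi$ by $\mu_Z(Y)-e_Z(Y)$, and outcome 3 lowers it by $15c-2e_Z(Y)$. Both amounts are at least $\max(1,e_Z(Y))$.

Hence there are at most $K$ splits, and at most $K$ edges between the final regions. Lemma 7 completes the proof, with error probability $\varepsilon/n$ allowed in each region. ∎

## 5. Proof of Theorem 2

Grids are the standard example for quadratic lower bounds [7]. The usual $L\times L$ grid uses $\Theta(L)$ terminals, which gives only $\Omega(kc)$. We steer the cut through a grid with only $O(\log L)$ terminals. For part (a) we also share most of these terminals among many grids.

We describe the graphs with integer capacities. The *cost* of a cut is its total capacity.

### 5.1 Selectors

Let $L=2^q$. For $0\le p<L$ and $0\le h<q$, let $p[h]$ be bit $h$ of $p$.

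A *selector* with weights $w_0,\dots,w_{q-1}$ on a path $v_0v_1\cdots v_L$ has two *control terminals* $z_{h,0},z_{h,1}$ for each level $h$. Whenever $1\le p<L$ and $p[h]\ne(p-1)[h]$, it has an edge of capacity $w_h$ from $v_p$ to $z_{h,p[h]}$. There are fewer than $L/2^h$ edges of level $h$.

The path is *cut at position $p$* if $v_0,\dots,v_p$ are on one side and $v_{p+1},\dots,v_L$ are on the other. The selector is *set to $i$* if each $z_{h,i[h]}$ is on the side of $v_0$ and each $z_{h,1-i[h]}$ is on the side of $v_L$.

**Lemma 9.** If the selector is set to $i$ and the path is cut at position $p$, then the selector edges cost
$$\gamma(i)+\sum_{h:\ p[h]\ne i[h]}w_h,$$
where $\gamma(i)$ does not depend on $p$.

*Proof.* Changing the position from $p-1$ to $p$ moves $v_p$ to the side of $v_0$. Consider a level $h$ with $p[h]\ne(p-1)[h]$. The edge $v_pz_{h,p[h]}$ leaves the cut if $p[h]=i[h]$, and enters it otherwise. The displayed sum changes by the same amount. ∎

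### 5.2 Contraction-based networks

Let $L=2^q$ be the largest power of two with $18L\le c$. Put $M=6L$.

A *block* is the grid on $\{0,\dots,L\}^2$. The edges of its boundary cycle are *heavy* and have capacity $M$. The other grid edges have capacity $1$. The four corners are terminals. The bottom side $v_p=(p,0)$ and the left side $v_p=(0,p)$ each carry a selector with all weights $1$.

Take $N=\lfloor(k-4q)/20\rfloor$ blocks. The assumption on $k$ gives $N\ge k/40$.

For each level $h$, divide the blocks into $\lceil N/2^{\lfloor h/2\rfloor}\rceil$ groups of at most $2^{\lfloor h/2\rfloor}$ blocks. Within a group, identify corresponding control terminals of level $h$. The number of terminals is then at most
$$4N+4\sum_{h<q}\bigl(N2^{-\lfloor h/2\rfloor}+1\bigr)\le20N+4q\le k.$$
Add isolated terminals to reach exactly $k$.

The total capacity incident with the control terminals of one selector, counted over all blocks that share them, is at most
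$$\sum_{h<q}\frac{L}{2^h}\,2^{\lfloor h/2\rfloor}\le3L.\tag{4}$$

Fix a block and an index $0\le i<L$. Let $A$ consist of the two left corners of this block and the terminals $z_{h,i[h]}$ of its bottom selector. Let $B$ consist of all other terminals.

**Claim.** The unique minimum $(A,B)$-cut is
$$X_i=A\cup\{(x,y)\text{ in the fixed block}:x\le i\},$$
and its cost is less than $c$.

*Proof.* The set $X_i$ cuts two heavy edges and $L-1$ unit grid edges. It cuts capacity at most $3L$ at the bottom control terminals, by (4), and capacity less than $2L$ in the left selector of the block. So its cost is less than $2M+6L=3M\le c$.

A minimum cut $X$ therefore has at most two heavy edges. It must cut both the bottom side and the top side of the fixed block. So it cuts each of them once, and cuts no other heavy edge.

It follows that the left side of the fixed block lies in $X$ and the right side lies outside $X$. The boundary of every other block lies outside $X$, and by minimality so does its interior.

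Let $p$ be the position at which $X$ cuts the bottom side. By Lemma 9, the cost of $X$ is the sum of three terms:

- a constant that does not depend on $X$;
- the Hamming distance between $p$ and $i$;
- the number of unit grid edges cut in the fixed block.

Each of the $L-1$ inner rows contains a cut edge. So $X$ can match the cost of $X_i$ only if $p=i$ and no edge of an inner column is cut. This forces $X=X_i$. ∎

The symmetric claim holds for the second coordinate.

Let $H$ be a contraction-based mimicking network. For each of these pairs $(A,B)$, a minimum cut of $H$ has the same cost as in $G$. It therefore lifts to the unique minimum cut of $G$. So $H$ does not identify two vertices that are separated by one of these cuts.

These cuts pairwise separate the $NL^2$ grid vertices with $0\le x,y<L$, including those in different blocks. Hence $H$ has at least $NL^2$ vertices and at least $2NL(L-1)$ adjacent pairs of vertices. Since $L>c/36$, Theorem 2(a) follows. ∎

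### 5.3 Arbitrary networks

Now let $q$ be the largest integer such that $L=2^q$ and $M=(4q+2)L$ satisfy $5M\le c$. Then $L=\Theta(c/\log c)$.

For each 0/1 matrix $\xi=(\xi_{xy})_{1\le x,y<L}$, build a graph $G_\xi$ as follows.

- Take the boundary cycle of the grid $\{0,\dots,L\}^2$, with heavy edges of capacity $M$. Its four corners are terminals.
- Order each of the four sides by increasing coordinate, and give it its own selector with weights $w_h=2^h$. Each selector has total capacity less than $qL$.
- For $1\le x,y<L$ add vertices $a_{xy}$ and $b_{xy}$. Row $y$ is the path $(0,y),a_{1y},\dots,a_{L-1,y},(L,y)$. Column $x$ is the path $(x,0),b_{x1},\dots,b_{x,L-1},(x,L)$.
- Add the edge $a_{xy}b_{xy}$ exactly when $\xi_{xy}=1$.

The edges in the last two items have capacity $1$ and are called *inner*. There are $8q+4$ terminals.

**Lemma 10.** The values $\min(c,\lambda_{G_\xi}(A,B))$ determine $\xi$.

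*Proof.* Fix $1\le i,j<L$. Put the corners $(0,L)$ and $(L,0)$ in $A$, and the other two corners in $B$. Divide the control terminals between $A$ and $B$ so that the left, right, top and bottom selectors are set to $j-1$, $j$, $i-1$ and $i$, respectively. Call these the *target positions*.

First suppose that the four sides are cut at their target positions. Then the side $X$ containing $A$ satisfies
$$\begin{aligned}(0,y)\in X&\iff y\ge j,&\qquad (L,y)\in X&\iff y\le j,\\ (x,L)\in X&\iff x<i,&\qquad (x,0)\in X&\iff x>i.\end{aligned}$$
We show that the least possible number of cut inner edges is $2L-4+\xi_{ij}$.

Every row other than $j$ and every column other than $i$ has its ends on different sides. This forces $2L-4$ cut edges. If $\xi_{ij}=1$, one more is forced by the path that follows row $j$ from $(0,j)$ to $a_{ij}$, crosses to $b_{ij}$, and follows column $i$ to $(i,0)$.

To attain this bound, put $a_{xy}$ and $b_{xy}$ in $X$ when
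$$(x<i\text{ and }y\ge j)\quad\text{or}\quad(x>i\text{ and }y\le j).$$
Also put $a_{ij}$ in $X$, and leave the remaining inner vertices outside $X$. Then row $j$ and column $i$ are uncut, and every other row and column is cut once. The only other inner edge that can be cut is $a_{ij}b_{ij}$.

This cut costs less than $4M+4qL+2L=5M\le c$. Every $(A,B)$-cut cuts all four sides, so a minimum one cuts each side exactly once.

It remains to compare other positions with the targets. Each non-corner boundary vertex meets exactly one inner edge. So moving one position from its target $p^*$ to $p$ saves at most $|p-p^*|$ inner edges. By Lemma 9, it raises the cost of that side's selector by
$$\sum_{h:\ p[h]\ne p^*[h]}2^h\ \ge\ |p-p^*|.$$
These bounds add over the four sides, so the target positions are optimal. Therefore
$$\lambda_{G_\xi}(A,B)=4M+\gamma(j-1)+\gamma(j)+\gamma(i-1)+\gamma(i)+2L-4+\xi_{ij}<c.$$
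Only the last term depends on $\xi$. ∎

**Proof of Theorem 2(b).** Suppose every $G_\xi$ has a mimicking network with at most $s$ edges, where $1\le s\le c^2$. Cap its capacities at $c$ and round them down to multiples of $1/(2s)$. Capping does not change the truncated cut values, and rounding changes them by less than $1/2$. They were integers, so the rounded network still determines them. By Lemma 10 it determines $\xi$.

After deleting isolated nonterminals, the rounded network and the locations of its terminals can be described with $O((s+q)\log c)$ bits. There are $2^{(L-1)^2}$ matrices $\xi$. Hence, for some $\xi$, every mimicking network of $G_\xi$ has
$$\Omega(L^2/\log c)=\Omega(c^2/\log^3c)$$
edges.

Take $\lfloor k/(8q+4)\rfloor=\Omega(k/\log c)$ disjoint copies of this $G_\xi$, and add isolated terminals to reach $k$. Let $H$ be a mimicking network for this graph, with edges of capacity zero removed.

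Terminals of different copies have minimum cut $0$, so they lie in different components of $H$. The components containing the terminals of one copy form a mimicking network for that copy. Summing over the copies gives $\Omega(kc^2/\log^4c)$ edges. ∎

## 6. What remains open

For $k\ge8\log_2c+40$, the optimal size of contraction-based connectivity-$c$ mimicking networks is $\Theta(kc^2)$. For arbitrary networks, a factor $O(\log^4c)$ separates our bounds. Our polynomial-time construction is randomized and loses a factor $O(\log 2c)$ in size. We have not removed either limitation.
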